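\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cN{\mathcal{N}}
\def\bT{{}^bT}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}

\begin{document}

\title[Log symplectic structures and hyperbolic actions]{Log symplectic structures and hyperbolic actions\\ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 53D17, 37C85; Secondary 22A22, 57R15}
\keywords{Log symplectic structures, normal crossings, hyperbolic actions, groupoids, $h$-principle}

\begin{abstract}
We determine which closed manifolds carry a log symplectic structure with simple normal crossings, and which carry a totally hyperbolic action of $\R^n$. In both cases the answer depends only on the stable tangent bundle. The proof builds a transverse family of hypersurfaces for which the logarithmic homomorphisms of Monthubert's groupoid yield a nondegenerate closed form.
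\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected $C^\infty$ manifold of dimension $n\geq 1$. A finite transverse family of closed embedded hypersurfaces of $M$ is called a \emph{decoupage} (\cite{Mon}); we call its members \emph{walls}. The vector fields tangent to the walls are the sections of a vector bundle $\bT M$ (see \cite{Mel}), and the exterior forms on this bundle are the \emph{logarithmic forms}.

A \emph{log symplectic structure} on $M$ consists of a decoupage and a closed nondegenerate logarithmic $2$-form (see \cite{GLPR}). The inverse of the form is a smooth Poisson structure, symplectic off the walls, whose Pfaffian vanishes simply along each wall.

An action of $\R^n$ on $M$ is \emph{totally hyperbolic} if its open orbits are free and if near every point, for suitable coordinates and a suitable basis of $\R^n$, its generators are
$$x_1\partial_1,\ \ldots,\ x_j\partial_j,\ \partial_{j+1},\ \ldots,\ \partial_n .$$

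The existence problem for log symplectic structures has mostly been studied for disjoint walls, the setting of V.~Guillemin, E.~Miranda and A.~R.~Pires (\cite{GMP}). An $h$-principle holds for open manifolds (\cite{FMM}). For closed manifolds there are cohomological obstructions, due to I.~M\u{a}rcu\c{t} and B.~Osorno Torres (\cite{MO}) and to G.~Cavalcanti (\cite{Cav}), who also built many examples in dimension four. When the walls may cross, the toric examples are classified in \cite{GLPR}, and further examples appear in \cite{MS} and \cite{LLSS}. We know of no general existence theorem for closed manifolds. The closest result is that of A.~Cannas da Silva (\cite{CdS}): every stably almost complex manifold of even dimension has a folded symplectic form. Such a form has zeros in place of poles, and does not define a Poisson structure.

Totally hyperbolic actions were studied by N.~T.~Zung and N.~V.~Minh (\cite{ZM}; see also C.~Camacho \cite{Cam}). They showed that every closed surface has one, and left the existence problem open in higher dimension.

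We solve these two existence problems (Theorems \ref{hyp} and \ref{symp}):
\begin{itemize}
\item if $n$ is even, $M$ has a log symplectic structure if and only if $TM$ is stably the sum of a complex vector bundle and of real line bundles;
\item $M$ has a totally hyperbolic action if and only if $TM$ is stably a sum of real line bundles.
\end{itemize}
Thus every closed orientable $4$-manifold is log symplectic. Every closed $3$-manifold and every homotopy sphere has a totally hyperbolic action, whereas $\mathbb{CP}^2$ has none.

Our starting point is the paper \cite{Mon} of B.~Monthubert. He attaches to a decoupage a Lie groupoid, its \emph{puff}, on which the logarithm of the normal dilation rate along a wall is a real-valued homomorphism. There the decoupage is given, and the homomorphisms serve to measure decay. Here the decoupage is the unknown. Each new wall brings a new homomorphism, hence a new closed $1$-form, and we add walls until a combination of these forms and of smooth closed forms is nondegenerate.

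\bigskip
Paragraph 2 recalls the puff and draws from it the necessary conditions. In paragraph 3 we prove that a field of $n$-planes with the right stable class can be approximated by the image of a closed logarithmic $1$-form. Both theorems are deduced from this in paragraph 4.

\begin{rem}
Using folds to gain flexibility on closed manifolds is an idea of Y.~Eliashberg (\cite{El}), and Theorem \ref{main} is a logarithmic relative of the wrinkled embedding theorem of \cite{EM2}. The difficulty specific to our case is that the residue of a closed form is constant along a connected wall, so that a fold cannot in general be turned into a pole. We use the holonomic approximation theorem of Eliashberg and N.~Mishachev (\cite{EM}), and Lemma \ref{jig} is modelled on W.~Thurston's jiggling (\cite{Th}).
\end{rem}

\section{Logarithmic forms on a decoupage}

\subsection{The puff and its homomorphisms}

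Let $(V_k)_{1\leq k\leq r}$ be a decoupage of $M$, and write $V_K=\bigcap_{k\in K}V_k$. Each wall is the transverse zero set of a section $f_k$ of a real line bundle $L_k$. We give $L_k$ a metric, hence a flat connection $\nabla$. The puff of \cite{Mon} can be written as the groupoid
$$\{(x,y,A_1,\ldots,A_r)\ :\ A_k:L_{k,y}\xrightarrow{\ \sim\ }L_{k,x},\quad f_k(x)=A_kf_k(y)\},$$
and the functions $\log|A_k|$ are homomorphisms from it to $\R$.

Differentiation in $(x,A)$ at the units gives its Lie algebroid,
$$\bT M=\{(\xi,c)\in TM\oplus\R^r\ :\ \nabla_\xi f_k=c_kf_k \text{ for all } k\}.$$
The homomorphisms become the closed logarithmic forms $d\log|f_k|$. In coordinates $((t_k)_{k\in K},z)$ with $V_k=\{t_k=0\}$, a frame of $\bT M$ is given by the $t_k\partial_{t_k}$ and the $\partial_{z_l}$.

The next fact is known (see \cite{Kl} for one wall).

\begin{prop}\label{stable}
One has $\bT M\oplus L_1\oplus\cdots\oplus L_r\simeq TM\oplus\R^r$.
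\end{prop}
\begin{proof}
The map $(\xi,c)\mapsto(\nabla_\xi f_k-c_kf_k)_k$ is onto $\bigoplus L_k$ by transversality, and its kernel is $\bT M$.
\end{proof}

Any finite family of line bundles comes from a decoupage: take the zero sets of generic sections.

\subsection{Marked bundles}

\begin{defi}
A marking of a vector bundle $W$ over $M$ is a family of smooth sections $s_k$ of $W|_{V_k}$ such that, at every point $x$, the $s_k(x)$ with $x\in V_k$ are linearly independent.
\end{defi}

The restriction $\nu_k$ of $t_k\partial_{t_k}$ to $V_k$, as a section of $\bT M$, does not depend on the coordinates. So $\bT M$ is canonically marked.

A marking extends locally to part of a frame. A partition of unity then gives the following \emph{extension property}: any smooth sections of another bundle $W'$ over the $V_k$ are the images of the $s_k$ under some bundle map $W\to W'$.

\begin{lem}\label{mark}
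If two marked bundles of rank $n+1$ are stably isomorphic, there is an isomorphism between them which preserves the markings.
\end{lem}
\begin{proof}
The rank exceeds $\dim M$, so the bundles are isomorphic, and we have to compare two markings of one bundle. Join them by generic paths of sections $s_k^\tau$, $\tau\in[0,1]$. The dependent $j$-tuples of vectors of $\R^{n+1}$ have codimension $n+2-j$, while $V_K\times[0,1]$ has dimension $n+1-j$ for $|K|=j$. So every $(s_k^\tau)$ is a marking. The extension property gives a smooth family of endomorphisms $Z^\tau$ with $Z^\tau s_k^\tau=\partial_\tau s_k^\tau$. Its integral is the required automorphism.
\end{proof}

\subsection{Closed forms and actions}

\begin{prop}\label{action}
If $M$ has a totally hyperbolic action, then $\bT M$ is trivial for some decoupage. Conversely, suppose that $\theta:\bT M\to\R^n$ is a closed logarithmic form, bijective on each fibre and exact off the walls. Then $M$ has a totally hyperbolic action.
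\end{prop}
\begin{proof}
Given an action, attach to a local branch $\{x_i=0\}$ of the singular set the vector of $\R^n$ whose generator is $x_i\partial_i$. It is the only vector whose generator vanishes on the branch with normal eigenvalue $1$, so it is locally constant along the branch. The branches through a point have independent vectors. Hence the branches with a given vector form a closed embedded hypersurface. These hypersurfaces make up a decoupage, and the generators are a frame of $\bT M$.

Conversely, the frame dual to $\theta$ consists of commuting vector fields, which define an action. Near a point lying exactly on the walls $V_k$, $k\in K$, closedness gives $\theta=\sum_{k\in K}c_k\,dt_k/t_k+d\phi$, with $\phi$ smooth and $c_k=\theta(\nu_k)$ constant. In a basis of $\R^n$ which begins with the $c_k$, the components of $\theta$ are the $d\log|t_ke^{\phi_k}|$ and the remaining $d\phi_l$. Since $\theta$ is bijective, the functions $t_ke^{\phi_k}$ and $\phi_l$ are coordinates, and they give the normal form. Finally, a primitive of $\theta$ maps an open orbit equivariantly to $\R^n$, so this orbit is free.
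\end{proof}

\section{The decoupage associated to a field of planes}

Let $(V_k)_{1\leq k\leq r}$ be a decoupage of $M$, possibly empty. Let $E$ be a Euclidean space with orthonormal vectors $e_1,\ldots,e_r$.

\begin{thm}\label{main}
Let $G\subset M\times E$ be a smooth subbundle of rank $n$, stably isomorphic to $\bT M$, with $e_k\in G_x$ for $x\in V_k$. Let $\cO$ be an open set of $n$-planes of $E$ which contains all the $G_x$.

Then, for some new decoupage of $M$, there is a closed $E$-valued logarithmic $1$-form, exact off the walls, which maps each fibre of the new bundle $\bT M$ bijectively onto a plane belonging to $\cO$.
\end{thm}

The proof takes the rest of this paragraph. We first solve the problem on a collar $Y$ of $M$ in $M\times\R$, with $G\oplus\R u$ in place of $G$, where $u$ is a new unit vector orthogonal to $E$. To remove $u$ we need a copy of $M$ in $Y$ which is transverse to the direction $u$. We take a polyhedral copy, insert several walls parallel to each of its facets, and tilt it slightly.

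We fix a small $\eps>0$. \emph{The constants $c$, $c_1$ and those implied by $O(\cdot)$ depend only on $n$.} Vectors are called \emph{$c$-independent} if their Gram matrix is $\geq c^2$.

\subsection{Choice of the directions}

\begin{lem}\label{jig}
There is $c\in(0,1)$ such that, for every small $\eps$, one can find a finite family of open sets $U_i\sub M$, compact sets $C_i\subset U_i$ and unit vectors $v_i^\circ\in E\oplus\R u$ $(i\in I)$ with the following properties at each $x\in M$:
\begin{enumerate}[(i)]
\item if $x\in U_i$, then $v_i^\circ$ is within $\eps$ of $G_x\oplus\R u$;
\item every unit vector of $G_x\oplus\R u$ is within $1/3$ of some $v_i^\circ$ with $x\in C_i$;
\item any $n+1$ or fewer of the vectors $u$, $e_k$ $(x\in V_k)$, $v_i^\circ$ $(x\in U_i)$ are $2c$-independent.
\end{enumerate}
\end{lem}
\begin{proof}
Take a Riemannian metric and a maximal $\varrho$-separated set of centres. The closed balls of radius $\varrho$ cover $M$. For small $\varrho$, each open ball of radius $2\varrho$ meets $O(1)$ others and at most $n$ walls, and $G$ varies by less than $\eps$ on it. For each centre $x_0$, cover the unit sphere of $G_{x_0}\oplus\R u$ by $O(1)$ caps of radius $1/8$. An index $i$ is a centre together with a cap, and $C_i\subset U_i$ are the two balls with that centre.

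We choose the $v_i^\circ$ one after the other, each in its cap, so that (i) and (ii) hold. At step $i$, consider $u$, the $e_k$ with $V_k\cap U_i\neq\emptyset$, and the earlier $v_l^\circ$ with $U_l\cap U_i\neq\emptyset$. There are $O(1)$ subspaces spanned by at most $n$ of these vectors. Their orthogonal projections to $G_{x_0}\oplus\R u$ are proper subspaces. Comparing volumes, we find $v_i^\circ$ in the cap at distance at least $c_0(n)>0$ from all these projections, hence from the subspaces themselves. Since $u$ and the $e_k$ are orthonormal, every family in (iii) has Gram determinant at least $c_0^{2n+2}$. This gives (iii).
\end{proof}

Let $(e'_i)$ be the standard basis of $\R^I$, and put
$$\E=E\oplus\R u\oplus\R^I,\qquad v_i=\frac{v_i^\circ+\eps e'_i}{\sqrt{1+\eps^2}} .$$
The extra coordinates will keep the walls with residue $v_i$ over $U_i$.

\subsection{Folding a collar}

We use holonomic approximation in the following form (\cite[Theorem 3.1.1]{EM}, with vertical perturbations as in \cite[\S 8.3]{EM}).

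\smallskip
\emph{Let $\phi_0$ be a smooth function and $\alpha$ a smooth $1$-form on $M\times\R$, both with values in $\E$. Then there are a smooth function $g_0:M\to\R$ and a smooth map $\phi$, defined near the graph of $g_0$, such that $(\phi,d\phi)$ is uniformly as close as one wishes to $(\phi_0,\alpha)$.}
\smallskip

\begin{prop}\label{collar}
There are a collar $Y=M\times[-a,a]$ with last coordinate $t$, smooth maps $\pi:Y\to M$ and $\iota:Y\to\E$, a smooth field of $(n+1)$-planes $\Pi_y\subset\E$, and numbers $\beta_0$, $b_*$ with the following properties.
\begin{enumerate}[(a)]
\item Near a point lying over exactly the walls $V_k$, $k\in K$, there are coordinates $((\hat t_k)_{k\in K},z)$ in which $\pi^{-1}(V_k)=\{\hat t_k=0\}$, the function $t$ depends only on $z$, and
$$\iota=\sum_{k\in K}(\beta_0+\hat t_k^{\,2})\,e_k+\iota^\circ(z).$$
Here $\iota^\circ$ is an immersion with values orthogonal to these $e_k$, and $\Pi$ is spanned by these $e_k$ and the image of $d\iota^\circ$. Off $\pi^{-1}(V_k)$ one has $\la e_k,\iota\ra>\beta_0$.
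\item The plane $\Pi_y$ is within $\eps$ of $G_{\pi(y)}\oplus\R u$.
\item There is a smooth section $N$ of $\Pi$ such that $dt=\la N,d\iota\ra$ and $d\iota(\partial_t)=N/|N|^2$.
\item One has $\la v_i,\iota\ra>b_*+1$ on $\pi^{-1}(C_i)$, and $\la v_i,\iota\ra<b_*$ off $\pi^{-1}(U_i)$.
\end{enumerate}
The same holds on a slightly larger open collar.
\end{prop}
\begin{proof}
Lemma \ref{mark} gives an isomorphism $\Theta:\bT M\oplus\R\to G\oplus\R u$ with $\Theta(\nu_k)=e_k$. We regard it as a translation invariant logarithmic form on $M\times\R$.

Choose compatible tubular neighbourhoods of the walls, as one does for the faces of a manifold with corners. They have normal coordinates $t_k$, defined up to sign, and near $V_K$ they give a local product of $V_K$ with a cube. Let $\rho_k$ be a function which equals $|t_k|$ near $V_k$, is smooth and positive off $V_k$, depends only on $|t_k|$ in the tube and is constant outside it. Then
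$$\alpha=\Theta-\sum_k e_k\,d\log\rho_k$$
kills the $\nu_k$, so it is an ordinary smooth form.

Let $\kappa$ be a smooth odd nondecreasing function with $\kappa(x)=0$ for $|x|\leq1/2$ and $\kappa(x)=x$ for $|x|\geq1$. Let $\varpi$ be the self-map of $M$, or of $M\times\R$, which replaces each $t_k$ by $\eta\kappa(t_k/\eta)$. Since $dt_k=t_k\cdot dt_k/t_k$, the form $\varpi^*\alpha$ tends uniformly to $\alpha$, as a logarithmic form, when $\eta\to0$. Take smooth functions $\chi_i$ supported in $U_i$ and equal to $1$ near $C_i$. Fix $\eta$ so small that $\varpi^*\alpha$ is very close to $\alpha$, and that $\chi_i\circ\varpi$ equals $1$ on $C_i$ and $0$ off $U_i$.

Next fix a smooth function $\beta$ on $[0,\infty)$, with $\beta'>0$ on $(0,\infty)$, such that $\beta(x)=\beta_0+x^2$ near $0$ and $\beta(x)=\log x$ for $x\geq\eta/4$.

Apply holonomic approximation to $\alpha$ and to $\phi_0=T\sum\chi_ie'_i$, where $T$ is large, with an error less than $\log2$. The map $\hat\phi=\phi\circ\varpi$ is defined near the graph of $g_0\circ\varpi$, and the logarithmic form
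$$\theta_0=\sum_k e_k\,d\log\rho_k+d\hat\phi$$
is as close to $\Theta$ as we wish. Let $\Pi$ be its image and $\pi$ the projection of $M\times\R$ to $M$. Then (b) holds.

The $e_k$-component of $\theta_0$ is $d\log\hat\rho_k$, where $\hat\rho_k=\rho_k\exp\la e_k,\hat\phi\ra$. Define $\iota$ by replacing the $e_k$-component of $\hat\phi$ by $\beta(\hat\rho_k)$, for each $k$. The $e_k$-components of $d\iota$ and $\theta_0$ differ only where $\hat\rho_k<\eta/4$, hence only where $|t_k|<\eta/2$. There we may use the coordinate $\hat t_k=t_k\exp\la e_k,\hat\phi\ra$ in place of $t_k$, and the other components of $\iota$ do not depend on it. So $d\iota$ has image $\Pi$ off the walls, and (a) holds if $t$ denotes the height above the graph of $g_0\circ\varpi$.

The components of $\iota$ in $E\oplus\R u$ are bounded independently of $T$. So (d) holds for large $T$, with $b_*=\eps T/2$.

Since $t$ depends only on $z$, it has a gradient $Z$ for the metric induced by $\iota^\circ$. These local gradients agree off the walls, hence everywhere. Put $N=d\iota(Z)$. The flow of $Z/|N|^2$ identifies a neighbourhood of the graph with $M\times[-a,a]$, and gives (c).
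\end{proof}

From now on, graphs over $M$ refer to the product structure of $Y$. We write $P$ for the orthogonal projection of $\E$ onto $\Pi$, and we set
$$h=\la u,\iota\ra,\qquad w=Pu .$$
For small $\eps$, Lemma \ref{jig}(iii) and (b) show that at a point over $x$, any $n+1$ or fewer of the vectors $w$, $e_k$ $(x\in V_k)$, $Pv_i$ $(x\in U_i)$ are $c$-independent.

\subsection{A polyhedral copy of the manifold}

For $p\in M=M\times\{0\}$, let $I_p$ be the set of $i$ such that $\pi(p)\in C_i$ and $\la v_i,N_p\ra>0$. By (c), the level sets of $\la v_i,\iota\ra$ near $p$ are graphs over $M$ when $i\in I_p$.

If $v\in\Pi_p$ is a unit vector orthogonal to $N_p$, then $\la v_i,v\ra>0$ for some $i\in I_p$. Indeed, Lemma \ref{jig}(ii) provides a $v_i$ within $1/2$ of $(v+N_p/|N_p|)/\sqrt2$. Now let $x\neq p$ tend to $p$ in $M\times\{0\}$. By (a), the vector $\iota(x)-\iota(p)$ is nonzero, and its limit directions are such vectors $v$. So there is a closed ball $D_p\subset M$ around $p$ such that
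$$\max_{i\in I_p}\ \la v_i,\iota(x)-\iota(p)\ra>0\qquad\text{for } x\in D_p\setminus\{p\}.$$

For a pair $j=(p,i)$ with $i\in I_p$, take $b_j$ slightly larger than $\la v_i,\iota(p)\ra$, and put
$$v_j=v_i,\qquad \ell_j=\la v_j,\iota\ra-b_j,\qquad H_j=\{\ell_j=0\}\subset Y .$$
If $D_p$ is small, $H_j$ contains the graph of a smooth function $g_j:D_p\to(-a,a)$, along which $\partial_t\ell_j>0$. The function $g_p=\min_{i\in I_p}g_{(p,i)}$ is positive at $p$ and negative on $\partial D_p$. By compactness we may keep only finitely many points $p$, in such a way that
\begin{equation}\label{cover}
g_p<0\text{ on }\partial D_p,\qquad \text{the sets }\{g_p>0\}\text{ cover } M .
\end{equation}
The graph of $\max_pg_p$ is our polyhedral copy of $M$. We call the retained pairs $j$ the \emph{facet indices}. We add the \emph{fold indices} $j=k\in\{1,\ldots,r\}$, with
$$v_k=e_k,\qquad\ell_k=\la e_k,\iota\ra-\beta_0,\qquad H_k=\pi^{-1}(V_k).$$
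For both kinds of indices we write $m_j=Pv_j$, so that $d\ell_j=\la m_j,d\iota\ra$.

By (d), the whole of $H_{(p,i)}$ lies over $U_i$. So any $n+1$ or fewer of the $H_j$ with distinct directions $v_j$ are transverse wherever they meet. A point $q$ where $n+1$ of them meet is called a \emph{vertex}. At a vertex we expand
$$w=\sum_{j\,:\,q\in H_j}a_j(q)\,m_j ,$$
and we put $a_j(q)=0$ if $q\notin H_j$. The vector $w$ is at distance at least $c$ from the span of any $n$ of these $m_j$. Hence $|a_j(q)|\geq c$ if $q\in H_j$.

\begin{lem}\label{generic}
After a small change of the levels $b_j$, condition \eqref{cover} still holds and moreover:
\begin{enumerate}[(i)]
\item two $H_j$ with the same direction are disjoint, no $n+2$ of the $H_j$ have a common point, and there are finitely many vertices;
\item if two vertices $q,q'$ satisfy $h(q)=h(q')$, then $a_j(q)=a_j(q')$ for every facet index $j$.
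\end{enumerate}
\end{lem}
\begin{proof}
Condition \eqref{cover} is open. For (i), take distinct levels. Among $n+2$ hypersurfaces with a common point, at least one has a facet index. The other $n+1$ meet in a finite set, which a generic level avoids.

For (ii), note that the vertices are locally smooth functions of $b=(b_j)$, with countably many local branches, and that $\partial h(q)/\partial b_j=a_j(q)$. The set where the function $h(q)-h(q')$ of $b$ vanishes while its gradient does not has measure zero.
\end{proof}

\subsection{Puff along parallel walls}

Fix $R>\sup_Y|h|$. For each facet index $j$, choose a smooth map $\sigma_j$ from $\R$ to the projective line $\R\cup\{\infty\}$, with finitely many zeros, all simple, such that:
\begin{itemize}
\item $|\sigma_j|\leq1$ on $[-R,R]$, $\sigma_j\in(0,\infty]$ elsewhere, and $\sigma_j=\infty$ outside $[-R-1,R+1]$;
\item for each vertex $q\in H_j$, $\sigma_j$ equals $\operatorname{sign}a_j(q)$ near $-h(q)$.
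\end{itemize}
Lemma \ref{generic} makes this possible. For a fold index, choose a smooth $\sigma_j:[0,\infty)\to[0,\infty]$, vanishing only at $0$, with $\sigma_j(x)=x$ near $0$ and $\sigma_j(x)=\infty$ for $x\geq1$.

For a small $\delta>0$, put
\begin{equation}\label{theta}
\lambda_j=\delta^4\sigma_j(\ell_j/\delta),\qquad \theta=d\iota+\sum_jv_j\,\frac{d\ell_j}{\lambda_j}.
\end{equation}

Let $J(y)$ be the set of $j$ with $\lambda_j(y)\neq\infty$. For these $j$ we have $|\ell_j(y)|\leq(R+1)\delta$. By compactness, for small $\delta$ the $H_j$, $j\in J(y)$, have a common point, whose distance to $y$ tends to $0$ with $\delta$, uniformly in $y$. Consequently:
\begin{itemize}
\item $|J(y)|\leq n+1$, and $|v_j-m_j|=O(\eps)$ at $y$ for $j\in J(y)$;
\item any $n+1$ or fewer of the vectors $w$, $m_j$ $(j\in J(y))$ are $c$-independent at $y$.
\end{itemize}

In particular the hypersurfaces $\{\lambda_j=0\}$ form a decoupage of $Y$, to which $\bT Y$ will refer. The form $\theta$ is logarithmic, closed, and exact off the walls. Up to a smooth closed form, it is a constant linear combination of the derivatives of the homomorphisms of the puff, if we count connected components as separate walls.

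Fix $y$ and write $J=J(y)$. Let $\mathbf m:\R^J\to\Pi_y$ be the matrix with columns $m_j$, and put $Q=\mathbf m^*\mathbf m$ and $\Lambda=\operatorname{diag}(\lambda_j)_{j\in J}$. Since $\lambda_j\geq-\delta^4$, we have $\Lambda+Q\geq c^2/2$ for small $\delta$. So the operators
$$S=(\Lambda+Q)^{-1}\mathbf m^*,\qquad B=1-\mathbf mS$$
have norm $O(1)$, and $B$ is symmetric. They depend continuously on $y$, because letting $\lambda_j$ tend to $\infty$ amounts to deleting $j$. From $\mathbf m^*B=\Lambda S$ we get
\begin{equation}\label{Bm}
\la Bm_j,x\ra=\la m_j,Bx\ra=\lambda_j\,(Sx)_j\qquad(x\in\Pi_y).
\end{equation}

\begin{lem}\label{ident}
The map $P\theta:\bT Y\to\Pi$ is an isomorphism. If it is used to identify the two bundles, then for $x\in\Pi$ and $v\in\E$,
$$\theta(x)=x+O(\eps)|x|,\qquad d\la v,\iota\ra(x)=\la BPv,x\ra .$$
\end{lem}
\begin{proof}
Off the walls, let $X=(d\iota)^{-1}(Bx)$. By \eqref{Bm}, $d\ell_j(X)/\lambda_j=(Sx)_j$. Therefore
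$$\theta(X)=Bx+\sum_{j\in J} v_j(Sx)_j=x+\sum_{j\in J}(v_j-m_j)(Sx)_j ,$$
and $P\theta(X)=x$. Near a point of the walls, a frame of the dual of $\bT Y$ is formed by the $d\ell_j/\lambda_j$ with $\lambda_j=0$ at that point, together with some forms $d\la v,\iota\ra$. All of these are bounded on $X$ when $|x|\leq1$. So $P\theta$ has a locally bounded inverse on a dense set, and is an isomorphism everywhere. The formulas extend by continuity.
\end{proof}

Let $B^+$ be defined like $B$, with $\max(\lambda_j,0)$ in place of $\lambda_j$.

\begin{lem}\label{Bplus}
One has $B=B^++O(\delta^4)$ and $\la B^+w,w\ra\geq c^4\|B^+\|$. If $\|B^+\|\leq1/2$, then $|J|=n+1$ and $\lambda_j\leq2\|B^+\|$ for all $j\in J$.
\end{lem}
\begin{proof}
The first assertion follows from the resolvent identity. For the others we may assume, by continuity, that all the $\lambda_j$ are positive. Then $B^+$ is the inverse of $A=1+\sum\lambda_j^{-1}m_j\otimes m_j$.

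If $|J|\leq n$, then $B^+$ is the identity on the orthogonal of the $m_j$. The component of $w$ in this subspace has norm at least $c$. So $\|B^+\|=1$ and $\la B^+w,w\ra\geq c^2$.

If $|J|=n+1$, let $\lambda$ be the largest $\lambda_j$, and let $x$ be a unit vector orthogonal to the $n$ other $m_j$. Then
$$A\geq1+c^2/\lambda,\qquad\la Ax,x\ra\leq1+1/\lambda,\qquad|\la w,x\ra|\geq c .$$
By the Cauchy--Schwarz inequality,
$$\la B^+w,w\ra\geq\frac{\la w,x\ra^2}{\la Ax,x\ra}\geq\frac{c^2}{1+1/\lambda}\geq\frac{c^4}{1+c^2/\lambda}\geq c^4\|B^+\| .$$
Likewise $\|B^+\|\geq\la Ax,x\ra^{-1}\geq\lambda/(1+\lambda)$, which gives the last assertion.
\end{proof}

\subsection{Restriction to a hypersurface}

For a smooth function $F$ on $Y$, let ${}^b\nabla F\in\Pi$ be the vector which represents $dF$ on $\bT Y\simeq\Pi$. For $c_1\in(0,1)$, consider the field of open convex cones
$$\cC=\{\xi\in\Pi\ :\ \la\xi,w\ra>c_1|\xi|\}.$$

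\begin{prop}\label{cone}
There is $c_1$, depending only on $n$, such that for all small enough $\delta$ and every facet index $j$, the vector ${}^b\nabla(\ell_j+\delta h)$ lies in $\cC$ wherever $\ell_j+\delta h=0$.
\end{prop}
\begin{proof}
At such a point $y$ we have $\lambda_j=\delta^4\sigma_j(-h(y))$. So $j\in J(y)$, and $Bm_j=O(\delta^4)$ by \eqref{Bm}. By Lemmas \ref{ident} and \ref{Bplus}, the vector in question is
$$\xi=Bm_j+\delta Bw=Bm_j+\delta B^+w+O(\delta^5).$$

Suppose first that $\|B^+\|\geq\delta^2$. Then $\xi=\delta B^+w+O(\delta^4)$ and $\delta\|B^+\|\geq\delta^3$. For small $\delta$, Lemma \ref{Bplus} gives
$$\la\xi,w\ra\geq\tfrac12c^4\delta\|B^+\|,\qquad|\xi|\leq2\delta\|B^+\|,$$
so $\xi\in\cC$ if $c_1<c^4/4$.

Suppose now that $\|B^+\|<\delta^2$. By Lemma \ref{Bplus}, $|J(y)|=n+1$ and $\Lambda=O(\delta^2)$. So $y$ is close to a vertex $q$ which lies on all the $H_l$, $l\in J(y)$. For small $\delta$ this forces $\lambda_j=\delta^4\operatorname{sign}a_j(q)$. Moreover $Sw=\mathbf m^{-1}w+O(\delta^2)$, so $(Sw)_j$ is within $c/2$ of $a_j(q)$. Then \eqref{Bm} gives
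$$\la Bm_j,w\ra=\lambda_j(Sw)_j\geq\tfrac12c\,\delta^4 .$$
As $|Bm_j|=O(\delta^4)$, the vector $Bm_j+O(\delta^5)$ lies in $\cC$ if $c_1$ is small in terms of $n$. The vector $\delta B^+w$ is zero or lies in $\cC$, by Lemma \ref{Bplus}. Hence $\xi\in\cC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\delta$. For each facet index $j=(p,i)$, the set $\{\ell_j+\delta h=0\}$ contains the graph of a smooth function $\tilde g_j$ on $D_p$, close to $g_j$, and \eqref{cover} remains true for the $\tilde g_j$. Along this graph, $d(t-\tilde g_j)$ is a positive multiple of $d(\ell_j+\delta h)$. By Proposition \ref{cone}, ${}^b\nabla(t-\tilde g_j)$ lies in $\cC$ on this compact graph, hence on a neighbourhood of it.

Let $\max_\tau$ and $\min_\tau$ be the regularized maximum and minimum, obtained by convolution in each variable with an even mollifier supported in $[-\tau,\tau]$ (see \cite[I.5.18]{Dem}). Their partial derivatives are nonnegative with sum $1$, and a variable farther than $2\tau$ from the extremum can be dropped. For small $\tau$, \eqref{cover} shows that
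$$g=\operatorname{max}_\tau\bigl\{\operatorname{min}_\tau\{\tilde g_{(p,i)}:i\in I_p\}\bigr\}_p$$
is a smooth function on $M$, the maximum at $x$ being taken over the $p$ with $x\in D_p$. Let $M'\subset Y$ be its graph, which is diffeomorphic to $M$.

At each point, $d(t-g)$ is a convex combination of forms $d(t-\tilde g_j)$ with $\tilde g_j-g=O(\tau)$ at that point. Since $\cC$ is convex, for small $\tau$ we have
$$\xi={}^b\nabla(t-g)\in\cC\quad\text{along }M'.$$
In particular $d(t-g)$ does not vanish on $\bT_yY$ for $y\in M'$. So $M'$ is transverse to all intersections of walls. It inherits a decoupage, for which $\bT M'=\xi^\perp\subset\Pi$.

Let $\theta'$ be the $E$-component of the restriction of $\theta$ to $M'$. It is logarithmic, closed, and exact off the walls. Let $x\in\xi^\perp$ be a unit vector at $y\in M'$. By Proposition \ref{collar}(b),
$$x=x_G+su+O(\eps),\qquad x_G\in G_{\pi(y)},\quad s\in\R .$$
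Since $\la\xi,x\ra=0$ and $\la\xi,u\ra=\la\xi,w\ra>c_1|\xi|$, we get $c_1|s|\leq|x_G|+O(\eps)$. Hence $|x_G|\geq c_1/3$ for small $\eps$. By Lemma \ref{ident}, $\theta'(x)=x_G+O(\eps)$.

So $\theta'$ is injective on $\bT_yM'$, and its image is within $O(\eps)$ of $G_{\pi(y)}$. The constant depends only on $n$, and the $G_x$ form a compact subset of $\cO$. If $\eps$ was chosen small enough at the start, the image belongs to $\cO$.
\end{proof}

\section{Existence theorems on closed manifolds}

\subsection{Totally hyperbolic actions}

Let $(W,(s_k))$ be a marked bundle. The extension property gives sections $\alpha_1,\ldots,\alpha_r$ of $W^*$ with $\alpha_k(s_l)=\delta_{kl}$ on $V_l$. Let $\cN$ be the $C^\infty(M)$-module of the sections of $W^*$ which kill every $s_k$. Note that $\cN$ and the $\alpha_k$ generate all the sections of $W^*$.

\begin{thm}\label{hyp}
A closed connected $n$-manifold $M$ has a totally hyperbolic action of $\R^n$ if and only if $TM$ is stably isomorphic to a sum of real line bundles.
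\end{thm}
\begin{proof}
The condition is necessary by Propositions \ref{action} and \ref{stable}.

Suppose that it holds, and take a decoupage defined by these line bundles. By Proposition \ref{stable}, $\bT M$ is stably trivial. Mark $W=M\times\R^n$ by constant vectors $s_k$ in general position. The $n$ components of $\gamma=\mathrm{id}-\sum s_k\alpha_k$ belong to $\cN$. So the map $(\alpha,\gamma):W\to E=\R^r\oplus\R^n$ sends $s_k$ to $e_k$ along $V_k$. It has the constant left inverse $\Psi(a,x)=x+\sum a_ks_k$.

Apply Theorem \ref{main} to the image $G$ of $W$, with $\cO$ the set of planes on which $\Psi$ is bijective. The resulting form, composed with $\Psi$, satisfies the hypotheses of Proposition \ref{action}.
\end{proof}

\begin{cor}
Every closed $3$-manifold and every closed stably parallelizable manifold has a totally hyperbolic action. A closed manifold with a nonzero rational Pontryagin class has none.
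\end{cor}
\begin{proof}
Over a $3$-complex, a stable bundle is determined by $w_1$ and $w_2$. A closed $3$-manifold satisfies $w_2=w_1^2$, so $TM$ is stably the sum of three copies of $\det TM$. The other assertions are immediate.
\end{proof}

Homotopy spheres are stably parallelizable (\cite{KM}), so they all carry such actions.

\subsection{Log symplectic structures}

Here $n$ is even.

\begin{lem}\label{const}
Let $(W,\omega)$ be a symplectic vector bundle of rank $n$ over $M$, and $(V_k)$ a decoupage. There are a Euclidean space $E$ with orthonormal vectors $e_k$, a constant $2$-form $\Omega$ on $E$, and a bundle map $W\to M\times E$ which pulls $\Omega$ back to $\omega$ and whose image contains $e_k$ along $V_k$.
\end{lem}
\begin{proof}
We first build, by induction on $k$, a marking such that
$$\omega(s_l,s_k)=1\quad\text{on }V_l\cap V_k,\text{ for }l<k .$$
Consider the points of $V_k$ which lie on exactly $j-1$ earlier walls. They form a manifold of dimension $n-j$. At such a point, the equations confine $s_k$ to an affine subspace of dimension $n-j+1$. At most one vector of this subspace is a combination of the earlier $s_l$. Indeed, an antisymmetric matrix of even size with entries $1$ above the diagonal is invertible, and we apply this in size $j-1$ or $j$, whichever is even.

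The equations have smooth local solutions with any admissible value at a given point, and these can be glued by a partition of unity. Since $n-j<n-j+1$, a generic solution avoids the bad vectors: one perturbs it successively over the strata, from the deepest one, independence being an open condition. This gives the marking.

Take $\alpha_k$ and $\cN$ as above, and put $\omega'=\omega-\sum_{l<k}\alpha_l\wedge\alpha_k$. Then $\omega'(s_l,s_k)=0$ on $V_l\cap V_k$. Extend the marking locally to a frame, and let $s^k$ be the element of the dual frame which corresponds to $s_k$. Locally, the other elements of the dual frame lie in $\cN$, and so do the $t_ks^k$. The coefficient of $s^l\wedge s^k$ in $\omega'$ belongs to the ideal $(t_l,t_k)$. Using a partition of unity, we can therefore write $\omega'$ as a finite sum $\sum\gamma_m\wedge\gamma'_m$ with $\gamma_m\in\cN$. After expanding the $\gamma'_m$, we may assume that each of them lies in $\cN$ or is one of the $\alpha_k$.

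So $\omega$ is a combination, with constant coefficients, of products of the $\alpha_k$ and of finitely many elements of $\cN$. These forms are the components of the required map, which sends $s_k$ to $e_k$.
\end{proof}

\begin{thm}\label{symp}
A closed connected manifold $M$ of even dimension has a log symplectic structure if and only if $TM$ is stably isomorphic to the sum of a complex vector bundle and of real line bundles.
\end{thm}
\begin{proof}
A log symplectic structure makes $\bT M$ a symplectic bundle, which therefore has a complex structure. So the condition is necessary by Proposition \ref{stable}.

Conversely, let $TM$ be stably isomorphic to $W\oplus L_1\oplus\cdots\oplus L_r$ with $W$ complex. Adding or splitting off trivial complex lines, we may assume that $W$ has real rank $n$. A Hermitian metric makes it symplectic. For a decoupage defined by the $L_k$, the bundle $\bT M$ is stably isomorphic to $W$.

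The map of Lemma \ref{const} is injective because $\omega$ is nondegenerate. Apply Theorem \ref{main} to its image $G$, with $\cO$ the set of planes on which $\Omega$ is nondegenerate. If $\theta$ is the resulting form, then $\Omega(\theta\,\cdot,\theta\,\cdot)$ is a nondegenerate logarithmic $2$-form. It is closed, since $\Omega$ is constant and $\theta$ is closed.
\end{proof}

\begin{cor}
Every closed stably almost complex manifold of even dimension is log symplectic, and the converse holds if $H^1(M;\Z/2)=0$. In particular, every closed orientable $4$-manifold is log symplectic, and a closed simply connected $6$-manifold is log symplectic if and only if it is $\mathrm{spin}^c$.
\end{cor}
\begin{proof}
If $H^1(M;\Z/2)=0$, all real line bundles are trivial. For an orientable manifold of dimension at most $6$, the only obstruction to a stable complex structure is the class $W_3$, which vanishes in dimension $4$.
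\end{proof}

\begin{rem}
The construction does not prescribe the decoupage, and the crossings cannot be avoided in general: with disjoint walls the obstructions of \cite{MO} and \cite{Cav} apply, and already exclude $S^4$. The existence problem with disjoint walls is not settled here.
\end{rem}

\end{document}
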